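\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proc}[thm]{}
\newcommand{\ot}{\otimes}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\gl}{\mathfrak{gl}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rel}{Rel}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\flip}{flip}

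\begin{document}
\title[Hecke symmetries of type $(m|n)$]{Braided Clifford Algebras and the Classification of Hecke Symmetries of Type $(m|n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This work classifies the Hecke symmetries whose quantum symmetric algebra has the Poincar\'e series $(1+t)^n(1-t)^{-m}$ of a vector superspace. We say that they are of type $(m|n)$. The integers $m,n$ are arbitrary, and the parameter $q$ is any non-zero complex number which is not a root of unity.

A Hecke symmetry defines a quantum group of type $A$, and its basic invariant is the birank. Using integrals and splitting comodules, Ph\`ung H\^o Hai \cite{hai99} described the representations in birank $(1,1)$. He deduced that such a symmetry lives on a plane, where all solutions are known \cite{gur,hiet,tt}. He later proved that the category of representations depends only on $q$ and the birank \cite{hai05}. What remains is to find the symmetries themselves. Those of type $(m|n)$ are exactly the ones of least dimension in birank $(m,n)$, and they define the quantum analogues of $GL(m|n)$.

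Earlier classifications concern small dimension or unitary solutions. Dimension three with $n=0$ was treated by Ewen--Ogievetsky \cite{eog} and Ohn \cite{ohn}; see also \cite{skr}. Neshveyev and Yamashita \cite{ny} classified the non-Kac compact quantum groups of $SU(m)$ type. For $n=0$ the classical counterpart of the problem is the theorem of Belavin and Drinfeld \cite{bd}. Their $r$-matrices were quantized by Hodges \cite{hod} in special cases and by Etingof, Schedler and Schiffmann \cite{ess} in general. For superalgebras the literal analogue of that theorem fails \cite{kar}, and there are further solutions, such as Olshanski's queer $R$-matrix \cite{ols}. Moreover, a solution at a fixed $q$ need not a priori belong to a family with a classical limit.

Our main result (Theorem \ref{main}) gives a bijection between conjugacy classes of Hecke symmetries of type $(m|n)$ and classes of quintuples $(\Lambda,\psi,\sigma;L,\beta)$. Here $(\Lambda,\psi,\sigma)$ is a multiplicative Belavin--Drinfeld datum for $\gl_m\oplus\gl_n$, defined on a sublattice $\Lambda$ of the weight lattice. Further, $L$ is a subobject of the $2mn$-dimensional odd part, and $\beta$ is an invariant quadratic form on $L$. The quintuple defines a Clifford algebra of dimension at most $2^{\dim L}[\bZ^{m+n}:\Lambda]$, and the only condition is that this be a full matrix algebra. The Hecke symmetry is then read off from its spin module. As consequences, all Hecke symmetries of type $(m|0)$ are of Belavin--Drinfeld form, and all quantum superspaces of type $(m|n)$ are Noetherian. Roots of unity and symmetries of larger dimension are not considered.

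Several ideas are borrowed. Clifford algebras describe module categories over finite supergroups in the work of Etingof and Ostrik \cite{eo}, and we filter comodule algebras as Mombelli \cite{mom} does. The grading in Section \ref{s3} is an algebraic substitute for the Woronowicz character used in \cite{ny}. The normal form there imitates the fiber functor of Etingof and Kazhdan \cite{ek}. The growth argument in Section \ref{s2} is in the spirit of Benson and Symonds \cite{bs}.

The work has two parts. After recalling known facts (Section \ref{s1}), we attach to a Hecke symmetry a semisimple module category over the even part of the quantum supergroup (Section \ref{s2}). We bring such categories to a normal form (Section \ref{s3}) and classify them (Section \ref{s4}). In the second part we determine the odd data (Section \ref{s5}), prove the classification, and work it out for birank $(1,1)$ (Section \ref{s6}).

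\section{Hecke Symmetries and the Quantum Supergroup}\label{s1}

We work over $\bC$ and use the language of \cite{egno}. A Hecke symmetry is an operator $R$ on the tensor square of a finite dimensional space which satisfies the braid equation and $(R-q)(R+q^{-1})=0$, and which is closed, i.e., has an invertible half dual. (The parameter in \cite{hai99} is our $q^2$.) The images of $R-q$ and $R+q^{-1}$ define quadratic algebras $\mathsf S_R$ and $\wedge_R$.

The Poincar\'e series of $\mathsf S_R$ is rational, with $m$ positive poles and $n$ negative roots \cite{haip}, and $(m,n)$ is the birank. Its numerator and denominator are integer polynomials with constant term $1$. By the inequality of the means, the dimension of the space is at least $m+n$, with equality exactly in type $(m|n)$.

Let $P=\bZ^{m+n}$, with basis $\epsilon_k$, and let $|\nu|$ be the sum of the last $n$ coordinates of $\nu$ modulo $2$. Let $U$ be the bosonization of $U_q(\gl(m|n))$, and let $\cC$ be the category of finite dimensional $U$-modules with weights in $P$, the parity being given by the weight. Weight spaces are written $X[\nu]$, and characters of $P$ are regarded as group-like operators. The vector module $V$ carries Manin's symmetry $\check R$ \cite{manin}. The following is a reformulation of a theorem of Hai.

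\begin{proc}\label{hai}{\rm\cite{hai05}} The map $F\mapsto F(\check R)$ is a bijection from isomorphism classes of fiber functors on $\cC$ to conjugacy classes of Hecke symmetries of birank $(m,n)$.
\end{proc}

Indeed, Hai gives a monoidal equivalence between the comodule categories of any two such symmetries, matching the symmetries. For $\check R$ the comodule category is $\cC$, cf.\ \cite{zhang}. To see this, note that by Schur--Weyl duality both categories have the same morphisms between tensor products of $V$ and $V^*$. Both have a splitting (typical) summand in a power of $V$, so their projectives are summands of sums of such products. These morphisms are generated by $\check R$ and the duality maps, so $F(\check R)$ determines $F$.

Let $U_0\subset U$ be the even Levi subalgebra and $\cC_0$ its category of finite dimensional modules with weights in $P$. It is semisimple. Reversing the order of the last $n$ indices, we identify $\cC_0$ with the tensor category of $U_q(\gl_m\oplus\gl_n)$, with the standard positive form $(\ ,\ )$ on $P$ and its braiding $c$. Let $\Pi$ be the set of simple roots of $\gl_m\oplus\gl_n$, and call $h(\nu)=(\rho,\nu)$ the height. In $\cC_0$ we have $V=V'\oplus V''$, with summands of dimensions $m$ and $n$. For dominant $\lambda$, let $v_\lambda$ be the highest vector of the simple module $V_\lambda$ and $w_\lambda$ the lowest vector of $V_\lambda^*$.

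Let $\chi$ be a bicharacter of $P$. Put $\Psi(\lambda,\mu)=\chi(\lambda,\mu)/\chi(\mu,\lambda)$ and
\[ D(\lambda,\mu)=q^{(\lambda,\mu)}\Psi(\lambda,\mu),\qquad a_\gamma=D(\,\cdot\,,\gamma),\qquad b_\gamma=D(\gamma,\,\cdot\,)^{-1}.\]
Twist the coproduct of $U_0$ by $\chi$. The standard theory then reads as follows.

\begin{proc}\label{even}{\rm\cite[Ch.\ 1, 4, 23, 25]{lus}}
(i) There are root generators $x_\alpha,y_\alpha$, $\alpha\in\Pi$, with
\[\Delta x_\alpha=x_\alpha\ot a_\alpha+1\ot x_\alpha,\qquad \Delta y_\alpha=y_\alpha\ot1+b_\alpha\ot y_\alpha,\]
and $[x_\alpha,y_\beta]=\delta_{\alpha\beta}(a_\alpha-b_\alpha)$. They generate algebras $N_+$ and $N_-$. An element of $N_+$ of positive height whose coproduct has no terms $x_\alpha\ot\,\cdot$ is zero.

(ii) The braiding is $\flip\circ D\Theta$. Here $\Theta=1+\sum x_\alpha\ot y_\alpha+\cdots$ is the canonical element of a pairing of $N_+$ with $N_-$ which is determined by the numbers $a_\alpha(\beta)$. Let $\Theta^a_{13},\Theta^b_{13}$ be obtained by inserting $a_\gamma$, resp.\ $b_\gamma$, in the middle of the terms of weight $(\gamma,-\gamma)$. Then
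\[(\Delta\ot1)\Theta=\Theta^a_{13}\Theta_{23},\quad (1\ot\Delta)\Theta=\Theta^b_{13}\Theta_{12},\quad
\Theta_{12}\Theta^a_{13}\Theta_{23}=\Theta_{23}\Theta^b_{13}\Theta_{12}.\]

(iii) Evaluation at $v_\lambda\ot w_\mu$ identifies $X[\nu]$ with the direct limit of the spaces $\Hom(V_\lambda\ot V_\mu^*,X)$, $\lambda-\mu=\nu$, along the maps
\[V_{\lambda+\kappa}\ot V_{\mu+\kappa}^*\to V_\lambda\ot V_\kappa\ot V_\kappa^*\ot V_\mu^*\to V_\lambda\ot V_\mu^*.\]
In bounded heights, the map $u\ot u'\mapsto uu'(v_\lambda\ot w_\mu)$ is injective on $N_+\ot N_-$ when $\lambda,\mu$ are large.
\end{proc}

For the odd part we use the untwisted coproduct. Normalize the two odd Chevalley generators so that $\Delta e_\pm=e_\pm\ot1+K\ot e_\pm$. Put $W_\pm=\ad(U_0)e_\pm$ and $W=W_+\oplus W_-$.

\begin{proc}\label{odd}
(i) $W$ is a Yetter--Drinfeld module over $U_0$ of dimension $2mn$, and $\Delta w=w\ot1+w_{-1}\ot w_0$. It has a full flag of graded subcomodules. Each quotient has odd weight, and its coaction is a character $\kappa$ with $\kappa(\nu)\in(-1)^{|\nu|}q^\bZ$.

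(ii) The spaces $U_k=(\bC+W)^kU_0$ form a Hopf filtration of $U$, and $\gr U=B\#U_0$. Here $B$ is the Nichols algebra of $W$, and its Poincar\'e series is $(1+t)^{2mn}$.

(iii) Write $c(w\ot x)=w_{-1}x\ot w_0$ and $\Rel=\ker(1+c)\subset W\ot W$. There is a morphism $\beta_0:\Rel\to\bC$ in $\cC_0$ such that the product in $U$ of any $r\in\Rel$ is $\beta_0(r)-r_{-1}\beta_0(r_0)$.
\end{proc}

Parts (i) and (ii) follow from the PBW theorem \cite{yam} and the description of coinvariants in a Nichols algebra \cite[\S8]{hs}. Each $W_\pm$ generates its Nichols algebra inside $U$, with $mn$ root vectors of square zero, and $c^2=1$ on $W_+\ot W_-$. For (iii), the product vanishes on $\Rel\cap W_\pm^{\ot2}$. The remaining summand $(1-c)(W_+\ot W_-)$ is generated over $U_0$ by $(1-c)(e_+\ot e_-)$, whose product is a non-zero multiple of $1-K^2$. Take for $\beta_0$ the corresponding multiple of the invariant pairing. The two expressions in (iii) are then equivariant and agree on the generator.

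\section{The Even Part of a Hecke Symmetry}\label{s2}

A module category over $\cC_0$ will be called \emph{classical} if it is semisimple and indecomposable, has finitely many simple objects, and the matrices of all $X\in\cC_0$ have a common positive eigenvector with eigenvalue $\dim X$.

Let $F$ be a fiber functor on $\cC$ with $\dim F(V)=m+n$. It makes the category of finite dimensional vector spaces a module category $\cN_F$ over $\cC$. Let $\cA_F=\Fun_\cC(\cC_0,\cN_F)$ be the category of module functors. The category $\cC_0$ acts on it by $Y\ot S=S(-\ot Y)$. The functor $\omega(S)=S(\bC)$ is a $\cC$-module functor. For every $\cC_0$-module category $\cM$, composition with $\omega$ is an equivalence
\begin{equation}\label{univ}
\Fun_{\cC_0}(\cM,\cA_F)\cong\Fun_\cC(\cM,\cN_F).
\end{equation}
Its inverse sends $\Phi$ to $S\mapsto\Phi(-\ot S)$.

\begin{lem}\label{fin} $\cA_F$ is the category of finite dimensional modules over a finite dimensional algebra. If $S,S'\in\cA_F$ are simple, then $S'$ is a subquotient of $Y\ot S$ for some $Y\in\cC_0$.
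\end{lem}
\begin{proof}
By \ref{odd}, $\Ind=U\ot_{U_0}-$ is a $\cC$-module functor $\cC_0\to\cC$, and $Y\subset\Res\Ind Y$. We have $S\circ\Res=F\ot\omega(S)$. Hence $\omega$ is faithful and exact. By adjunction $\Hom(S,F\circ\Ind)=\omega(S)^*$, so $F\circ\Ind$ is an injective cogenerator. This gives the first claim.

The $U_k$ filter $\Res\Ind$ by module subfunctors, with quotients $B_k\ot-\cong-\ot B_k$. So $(F\circ\Ind)\ot\omega(S)=S\circ\Res\Ind$ is filtered by the objects $B_k\ot S$. It contains $S'$.
\end{proof}

\begin{thm}\label{ss} The semisimple objects of $\cA_F$ are preserved by $\cC_0$, and they form a classical module category $\cM_F$.
\end{thm}
\begin{proof}
Put $\dim S=\dim\omega(S)$ and $Y_r=(\bC\oplus V\oplus V^*)^{\ot r}$. Both $Y_r$ and its dual multiply dimensions by $\dim Y_r$, and every simple object of $\cC_0$ occurs in some $Y_r$. Let $S_0$ be the sum of the simple objects of $\cA_F$. Let $\cA'$ consist of the subquotients of the objects $X\ot S_0$, $X\in\cC_0$. It is stable under $\cC_0$, and it is the category of modules over a quotient algebra. For $Y=Y_r$ with $r$ large, $Y^*\ot S_0$ is a faithful module over this quotient. Put $d=\dim Y$. We must show that $\cA'$ is semisimple.

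For $S\in\cA'$ let $0\to\Omega\to Q\to S\to0$ be the projective cover in $\cA'$, and put $e(S)=\dim\Omega$. The object $Y\ot Q$ is projective. Let $T$ be its top and $T'$ the image of $Y\ot\Omega$ in $T$. The morphisms $Q\to Y^*\ot S_0$ are jointly injective, and by adjunction they factor through $Y^*\ot T$. Hence $\Omega$ embeds in $Y^*\ot T'$, and $\dim T'\geq e(S)/d$. On the other hand, $Y\ot Q$ is the sum of the projective covers of $Y\ot S$ and of $T'$. Therefore
\[e(Y\ot S)\leq(d-d^{-1})\,e(S).\]

Suppose that $S$ is not projective. For $X\neq0$, $S$ is a summand of $X^*\ot X\ot S$, so $e(X\ot S)\geq1$. As $e$ is additive on direct sums, the length of $Y^{\ot k}$ in $\cC_0$ is at most $(d-d^{-1})^ke(S)$. By Weyl's dimension formula, that length is at least $d^k$ divided by a polynomial in $k$. This is a contradiction.

By Lemma \ref{fin}, $\cM_F$ is indecomposable, so the matrix of $Y_1$ is irreducible. Its Perron--Frobenius vector is then an eigenvector of every $X$, with eigenvalue $d(X)$, and $d(X)\geq1$ for $X\neq0$. Thus $d(X)^k$ is at least the length of $X^{\ot k}$, whence $d(X)\geq\dim X$. Equality holds for the $Y_r$, hence for their summands.
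\end{proof}

\section{A Normal Form for Module Categories}\label{s3}

Let $\cM$ be a classical module category with simple objects $S_i$, $i\in I$. Put $G_{ji}(X)=\Hom(S_j,X\ot S_i)$ and $G_i=\bigoplus_jG_{ji}$. Then $G$ is a monoidal functor to $I\times I$-graded spaces. Comparison of the pivotal structures gives a monoidal automorphism $g$ of $G$. The left partial trace, formed with the duality maps of $\cC_0$, is the ordinary partial trace with $g$ inserted. In particular
\begin{equation}\label{qdim}
\tr(g\,|\,G_i(X))=\sum_\nu q^{-2h(\nu)}\dim X[\nu]\qquad(i\in I).
\end{equation}
Fix a homomorphism $\val:\bC^\times\to\bQ$ with $\val(q)=-1/2$.

\begin{lem}\label{grading} There are a transitive action of $P$ on $I$ and rational numbers $r_i$ with the following property. Give the generalized $z$-eigenspace of $g$ in $G_{ji}(X)$ the degree $\val(z)+r_i-r_j$. Then the part of degree $d$ has dimension $\sum\dim X[\nu]$, the sum being over all $\nu$ with $h(\nu)=d$ and $i+\nu=j$.
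\end{lem}
\begin{proof}
The eigenvalues of $g$ generate a group $\Gamma\times A$, with $\Gamma$ finite and $A$ free of finite rank. Counting them gives a homomorphism $\ch$ from the Grothendieck ring of $\cC_0$ to matrices over $\bZ[A]$, indexed by $I\times\Gamma$. It sends duals to adjoints. At a unitary character of $A$, the matrices $\ch X$ are normal, commute, and have norm at most $\dim X$. A joint eigenvalue is the evaluation of characters at a point $(t_k)\in(\bC^\times)^{m+n}$. Taking for $X$ the symmetric powers of $V',V''$ and their duals, we get $|t_k|=1$.

An integer Laurent polynomial of Mahler measure $1$ is, up to a signed monomial, a product of cyclotomic polynomials in monomials \cite{boyd}. Apply this to $\det\sum_k(-1)^k\ch(\wedge^kV')x^{m-k}$, and likewise for $V''$. We find that the coordinates $t_k$ of each generic joint eigenvalue are roots of unity times elements of $A\ot\bQ$. Call their values under $\val$ the slopes. By \eqref{qdim}, on each connected component of $I\times\Gamma$ some joint eigenvalue has the slopes $h(\epsilon_k)$. Now substitute $z\mapsto s^{\val(z)}$, with $s$ a variable.

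Let $p_N$ be the Adams operations. We shall use the following remark. Suppose that for a fixed $e$ and infinitely many $N$ we have $\ch(p_{N+e}X)=\sum_ds^{Nd}Q_d$, where the $Q_d$ are finitely many matrices of rational functions in a root of $s$. Then the $Q_d$ have entries in $\bZ[s^\bQ]$. Indeed, the left side has norm at most $\dim X$ on the unit circle, so by Parseval's identity its entries have a bounded number of terms. Expand at $s=0$, let $N$ grow, and use induction starting from the least $d$.

We claim that all joint eigenvalues on a connected component have the same slopes. To each of them attach the concave polygon whose value at $k\leq m$ is the sum of its $k$ largest slopes on $V'$. Let $(k,d)$, $k\geq1$, be a vertex of the least concave majorant of these polygons. Every polygon through this point has a vertex there. So for $X=\wedge^kV'$, $e=0$ and sufficiently divisible $N$, the matrix $Q_d$ is a non-zero self-adjoint idempotent over $\bZ[s^\bQ]$. The constant term of each diagonal entry equals the sum of the squares of all coefficients in its row. Hence $Q_d$ is diagonal with entries $0$ and $1$. It commutes with every $\ch X$, so $Q_d=1$. Thus all the polygons pass through all the vertices of the majorant, and they coincide. The same holds for $V''$.

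Pass to the matrices indexed by $I$. Let $\pi_k$ act on each joint eigenspace by the coordinate $t_k$ of slope $h(\epsilon_k)$. These slopes are distinct within each block. By the remark, with $e=1$ and $X=V',V''$, the $\pi_k$ are unitary matrices over $\bZ[s^\bQ]$, hence signed monomial matrices. Their sum $\ch V$ has at $s=1$ a positive eigenvector with eigenvalue $m+n$. Looking at its largest coordinates and using connectedness, we see that all signs are positive. So the $\pi_k$ define a transitive action of $P$ on $I$, and $\ch X=\sum\dim X[\nu]\,\pi^\nu$. The exponents of $s$ in $s^{-h(\nu)}\pi^\nu$ form a cocycle $P\to\bQ^I$ which vanishes on a subgroup of finite index. It is therefore a coboundary, and this gives the $r_i$.
\end{proof}

We write $I=P/\Lambda$. The grading of Lemma \ref{grading} is compatible with tensor products.

\begin{pro}\label{normal} There is an alternating bicharacter $\psi$ of $\Lambda$ with the following property. For any $\chi$ with $\Psi|_{\Lambda\times\Lambda}=\psi$, there are natural isomorphisms $\iota_i:X\to G_i(X)$ under which the map $X\ot(Y\ot S_i)\to(X\ot Y)\ot S_i$ is $\chi J(i+\nu)$ on $X\ot Y[\nu]$. Here $J(j)=1+J_1(j)+J_2(j)+\cdots$, and $J_k(j)\in N_+\ot N_-$ is a sum of tensors of heights $(k,-k)$ with total weight in $\Lambda$. On $X\ot Y[\nu]\ot Z$ we have
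\begin{equation}\label{twist}
(\Delta\ot1)(J(j))\,J(j+\nu)_{12}=(1\ot\Delta)(J(j+\nu))\,J(j)_{23}.
\end{equation}
\end{pro}
\begin{proof}
The top degree part of $G_i(V_\lambda)$ and the bottom degree part of $G_i(V_\mu^*)$ are lines. Denote generators by $\bar v_\lambda$ and $\bar w_\mu$, omitting the labels $i$. The maps in \ref{even}(iii) carry the lines $\bC\bar v\ot\bar w$ onto one another. So there are natural maps $\iota_i$, unique up to factors depending on $i$ and the weight, such that $\iota(v_\lambda\ot w_\mu)$ spans $\bC\bar v_\lambda\ot\bar w_\mu$. They send $X[\nu]$ to the part of $G_{i+\nu,i}(X)$ of degree $h(\nu)$.

Let $x=\varphi(v_\lambda\ot w_\mu)$ and $y=\varphi'(v_{\lambda'}\ot w_{\mu'})$ for morphisms $\varphi,\varphi'$. Since $c(v_{\lambda'}\ot w_\mu)$ is a multiple of $w_\mu\ot v_{\lambda'}$, the vector $\iota(x\ot y)$ is a non-zero multiple of
\begin{equation}\label{ek}
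(\varphi\ot\varphi')\bigl(\bar v_\lambda\ot c(\bar v_{\lambda'}\ot\bar w_\mu)\ot\bar w_{\mu'}\bigr).
\end{equation}
The coefficient of $\bar w_\mu\ot\bar v_{\lambda'}$ in $c(\bar v_{\lambda'}\ot\bar w_\mu)$ is not zero, because by duality it is given by $c^{-1}$ on the top line $\bC\bar v_\mu\ot\bar v_{\lambda'}$. Hence $\iota(x\ot y)$ is a non-zero multiple of $\iota(x)\ot\iota(y)$, plus terms whose first factor has larger degree. There are no such terms when $x$ is the highest, or $y$ the lowest, vector of a simple module.

The product $\wedge^{k-1}V'\ot V'\to\wedge^kV'$ sends the highest vector times the basis vector $e_k$ to a highest vector. So $\iota(e_k)\neq0$. The degrees are distinct, so $\iota$ is bijective on $V'$, and likewise on $V''$. It is bijective on one-dimensional modules. By triangularity it is bijective on tensor products of these, hence on all modules.

Write $c(\bar v_{\lambda'}\ot\bar w_\mu)=\sum\iota(uw_\mu)\ot\iota(u'v_{\lambda'})$ with homogeneous $u\in N_+$, $u'\in N_-$. The vector $\bar v_\lambda\ot\iota(uw_\mu)$ is proportional to $\iota(u(v_\lambda\ot w_\mu))$, and similarly for $u'$. So \eqref{ek} is a combination of the vectors $\iota(ux)\ot\iota(u'y)$. Thus on $X[\nu_1]\ot Y[\nu_2]$ the associativity map is a series in $N_+\ot N_-$, with the stated heights and weights, depending only on $(i,\nu_1,\nu_2)$.

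Its constant term is a $2$-cocycle on $P$ with values in $(\bC^\times)^I$. By Shapiro's lemma, its class is an alternating bicharacter $\psi$ of $\Lambda$, and after rescaling $\iota$ the cocycle equals $\chi$. Write the series as $\chi J(i;\nu_1,\nu_2)$. In the pentagon equation, take the terms of height zero in the first factor, and then those of height zero in the third. They give
\[J(i;\nu_1+\nu_2,\nu_3)=J(i;\nu_2,\nu_3),\qquad J(i+\nu_3;\nu_1,\nu_2)=J(i;\nu_1,\nu_2+\nu_3).\]
So $J(i;\nu_1,\nu_2)$ depends only on $i+\nu_2$, and the pentagon equation becomes \eqref{twist}.
\end{proof}

Write $J_1(j)=\sum f_{\alpha\beta}(j)\,x_\alpha\ot y_\beta$. Let $a(\nu),b(\nu)$ be the diagonal matrices with entries $a_\alpha(\nu),b_\alpha(\nu)$. The terms $x_\alpha\ot\,\cdot\,\ot y_\beta$ of \eqref{twist} give
\begin{equation}\label{ric}
(1+f(j+\nu))\,a(\nu)\,f(j)=f(j+\nu)\,b(\nu)\,(1+f(j)).
\end{equation}
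The characters $a_\alpha$ are distinct on $\Lambda$, as one sees by evaluating $a_\alpha/a_\beta$ at a multiple of $\alpha-\beta$. So are the $b_\alpha$.

\begin{lem}\label{inv} The matrices $1+f(j)$ are invertible.
\end{lem}
\begin{proof}
By \eqref{ric}, $a(\nu)$ maps $\ker(1+f(j))$ into $\ker(1+f(j+\nu))$. So this kernel is a coordinate subspace, independent of $j$. Let $K_-\subset N_-$ be spanned by the weight components of the second legs of all $\Theta J(j)$. Let $K_+\subset N_+$ be spanned by those of the first legs of the inverse of $J$. Since $\Theta J=1+\sum(1+f)_{\alpha\beta}\,x_\alpha\ot y_\beta+\cdots$, it suffices to show that every $y_\beta$ lies in $K_-$.

\emph{Step 1.} For weight vectors $y\in Y$ and $\eta\in Y[\nu]^*$, the braiding on $Y\ot X\ot S_i$ defines an operator on $X$,
\[\varrho_i(\eta,y)x=(1\ot\eta)\,J^{-1}\flip D\Theta J\,(y\ot x).\]
Call a family of subspaces $Z_i\subset X$ stable if $\varrho_i(\eta,y)Z_i\subset Z_{i+\nu}$ in all cases. Take $Y=V_\lambda$, and let $\eta_\lambda$ be dual to $v_\lambda$. Then $\varrho_i(\eta_\lambda,v_\lambda)=D(\lambda,\,\cdot\,)$. These operators, for dominant $\lambda\in\Lambda$, separate weights. So a stable family is a single weight-graded subspace $Z$. The operators $\varrho_i(\eta_\lambda,y)$ and $\varrho_i(\eta,v_\lambda)$, for $\lambda$ large, show that $Z$ is preserved by $K_-$ and $K_+$.

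Fix $i$ and a weight vector $x$. By the hexagon axiom, the vectors $\varrho_i(\eta,y)x$ span a stable family, and they lie in $K_+K_-x$. Hence the least stable subspace containing $x$ is $K_+K_-x$. In particular $K_-K_+x\subset K_+K_-x$. Taking $x=v_\lambda\ot w_\mu$ and using \ref{even}(iii), we obtain:
\begin{itemize}
\item[$(*)$] If $x_\alpha\in K_+$ and $u'\in K_-$, then $[x_\alpha,u']$ acts on each weight space as an element of $K_-$. If $y_\alpha\in K_-$ and $u\in K_+$, then $[u,y_\alpha]$ acts on each weight space as an element of $K_+$.
\end{itemize}

\emph{Step 2.} We show that a stable subspace $Z\subset V'$ of dimension $k>0$ is spanned by the last $k$ basis vectors. It defines a subfunctor of $V'\ot-$. The $r$-th power of this subfunctor is a stable, hence graded, subspace of $V'^{\ot r}$. As $J$ is triangular, this subspace has the same character as $Z^{\ot r}$, so it equals $Z^{\ot r}$. Hence the antisymmetrizers $A_r$ restrict to it, $A_{k+1}$ vanishes there, and $A_k$ projects onto a line. The weight $\epsilon$ of this line is the sum of the weights of $Z$.

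The left partial trace of $c$ on $V'\ot V'$ is $q^m$. The same is true on $Z\ot Z$, since $c(V'\ot Z)\subset Z\ot V'$ and $g$ is diagonal on $V'$. Let $z$ be the trace of $g$ on $Z$, a function on $I$, and put $[r]=(q^r-q^{-r})/(q-q^{-1})$. With $A_r$ acting on the last $r$ factors, we have
\[[r+1]A_{r+1}=A_r(q^r-[r]c_{12})A_r.\]
So the partial trace of $A_{r+1}$ on the powers of $Z$ is $[r+1]^{-1}(q^rz-[r]q^m)A_r$. The case $r=k$ gives $z=q^{m-k}[k]$. The cases $r<k$ then show that $g$ acts on the line by $q^{k(m-k)}$, at every label. Applying $\val$ and averaging over $I$, we get $h(\epsilon)=-k(m-k)/2$. This is the least possible height, which proves the claim.

\emph{Step 3.} Let $e_1,\dots,e_m$ be the basis of $V'$. Write $k\to l$ if an element of $K_-$ (for $k<l$) or of $K_+$ (for $k>l$) sends $e_k$ to $e_l$. We must show that $k\to k+1$ for all $k<m$. For $k<p-1$, $(*)$ gives two rules:
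\begin{itemize}
\item[(a)] $k\to p$ and $p\to p-1$ imply $k\to p-1$;
\item[(b)] $p\to k$ and $p-1\to p$ imply $p-1\to k$.
\end{itemize}
Suppose $k$ is the largest index for which $k\to k+1$ fails. By Steps 1 and 2, $e_{k+1}\in K_+K_-e_k$. So $k\to p\to k+1$ for some $p>k+1$; take the least such $p$. The stable subspace generated by $e_p$ contains $e_{k+1}$, hence $e_{p-1}$. So $p'\to p-1$ for some $p'\geq p$, and repeated use of (b) gives $p\to p-1$. By (a), $k\to p-1$. Hence $p-1>k+1$, and (b) gives $p-1\to k+1$. This contradicts the choice of $p$. The argument for $V''$ is the same.
\end{proof}

\section{Belavin--Drinfeld Data}\label{s4}

A \emph{Belavin--Drinfeld datum} consists of a sublattice $\Lambda\subset P$ of finite index, an alternating bicharacter $\psi$ of $\Lambda$, and a bijection $\sigma$ between two subsets of $\Pi$, without cycles. For $\alpha$ in the domain of $\sigma$ we require
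\begin{equation}\label{res}
\alpha-\sigma\alpha\in\Lambda,\qquad\psi(\alpha-\sigma\alpha,\nu)=q^{(\alpha+\sigma\alpha,\nu)}\quad(\nu\in\Lambda).
\end{equation}
The vectors $\alpha-\sigma\alpha$ are part of a basis of $P$. Hence $\psi$ extends to an alternating bicharacter $\Psi$ of $P$ for which \eqref{res} holds for all $\nu\in P$, that is, $a_\alpha=b_{\sigma\alpha}$. Fix such a $\Psi$ and a corresponding $\chi$. Fix also a linear form $\xi:P\to\bZ$ with $\xi(\sigma\alpha)>\xi(\alpha)$.

Since $a_\alpha(\beta)=b_\beta(\alpha)^{-1}$, we have $a_{\sigma\alpha}(\sigma\beta)=a_\beta(\sigma\alpha)^{-1}=a_\alpha(\beta)$. So the rules $x_{\sigma\alpha}\mapsto x_\alpha$ and $y_\alpha\mapsto y_{\sigma\alpha}$, with the other generators sent to zero, define mutually adjoint endomorphisms $\sigma_\pm$ of $N_\pm$. Put
\[\Theta^{(k)}=(\sigma_+^k\ot1)\Theta=(1\ot\sigma_-^k)\Theta,\qquad J_\sigma=\Theta^{(1)}\Theta^{(2)}\cdots.\]
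The product is finite, and every term of $J_\sigma-1$ lowers $\xi$. This is a version of the twist of \cite{ess}. We need it at a fixed $q$, so we give a direct proof.

\begin{lem} The constant family $J_\sigma$ satisfies \eqref{twist}.
\end{lem}
\begin{proof}
Put $A_k=\Theta^{(k)}_{12}$ and $A'_k=\Theta^{(k)}_{23}$. For $0\leq j<k$, let $C_k^j$ be $\Theta^{(k)}_{13}$ with $a_{\sigma^j\gamma}$ in the middle, $\gamma$ being the weight of the first leg. Apply powers of $\sigma_+$ and $\sigma_-$ to the outer factors in \ref{even}(ii). We get
\[(\Delta\ot1)\Theta^{(k)}=C_k^0A'_k,\qquad(1\ot\Delta)\Theta^{(k)}=C_k^{k-1}A_k,\]
and $A'_lC_{k+l}^{k-1}A_k=A_kC_{k+l}^kA'_l$. The left side of \eqref{twist} is
\[C_1^0\,(A'_1C_2^0)(A'_2C_3^0)\cdots A_1A_2\cdots.\]
Moving $A_1$ to the left through the brackets turns this into
\[C_1^0A_1\,C_2^1\,(A'_1C_3^1)(A'_2C_4^1)\cdots A_2A_3\cdots.\]
Continuing, we reach $C_1^0A_1\,C_2^1A_2\cdots A'_1A'_2\cdots$, which is the right side.
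\end{proof}

Let $\cM(\Lambda,\psi,\sigma)$ be the category of finite dimensional $P/\Lambda$-graded spaces, on which $\cC_0$ acts by the tensor product with associativity map $\chi J_\sigma$.

\begin{thm}\label{bd} Every classical module category over $\cC_0$ is equivalent to $\cM(\Lambda,\psi,\sigma)$ for a unique Belavin--Drinfeld datum. Its autoequivalences are generated by the translations of $P/\Lambda$ and by the characters of $P$ which are trivial on all $\alpha-\sigma\alpha$.
\end{thm}
\begin{proof}
By Lemma \ref{inv} we may put $\theta=f(1+f)^{-1}$. Then \eqref{ric} reads
\[a(\nu)\,\theta(j)=\theta(j+\nu)\,b(\nu).\]
If $\theta_{\alpha\beta}\neq0$, then $\alpha-\beta\in\Lambda$ and $a_\alpha=b_\beta$ on $\Lambda$. Hence the support of $\theta$ is the graph of a partial bijection $\sigma$ satisfying \eqref{res}. A cycle with sum $\gamma$ would give $q^{2(\gamma,\nu)}=1$ for all $\nu\in\Lambda$, which is impossible. The support of $f=\theta+\theta^2+\cdots$ is the transitive closure of this graph. So $\sigma$ does not change when $\iota$ is rescaled, and we may use the $\chi$ fixed above. Then $\theta$ is constant. Rescaling $\iota$ by a character of $P$ makes its non-zero entries equal to $1$. Now $J$ and $J_\sigma$ agree in height one.

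Suppose they agree in heights less than $k$, where $k\geq2$. Write their difference in height $k$, at a label $j$, as $\sum u\ot u'$ with the $u'$ linearly independent. Define $\partial_\alpha u,\partial'_\alpha u\in N_+$ by
\[[u,y_\alpha]=(\partial_\alpha u)a_\alpha-(\partial'_\alpha u)b_\alpha.\]
The part of $\Delta u$ with first factor $x_\alpha$ is $x_\alpha\ot(\partial_\alpha u)a_\alpha$. Compare the terms of \eqref{twist} of height $1$ in the first factor and $-k$ in the third. We get $(\partial_\alpha u)a_\alpha+\sum_\beta f_{\alpha\beta}[u,y_\beta]=0$. Multiplication by $(1+f)^{-1}$ gives $\partial_\alpha u=\partial'_{\sigma\alpha}u$, the right side being zero when $\sigma\alpha$ is undefined. A non-zero weight component of $u$ with maximal $\xi$ would therefore be killed by every $\partial_\alpha$, contrary to \ref{even}(i). So $J=J_\sigma$.

The automorphism $g$ is canonical. So are the grading, the action of $P$ on $I$, and $\iota$ up to rescaling. Hence the datum is an invariant of $\cM$. In $\cM(\Lambda,\psi,\sigma)$ the twist preserves heights, so $g$ is diagonal on $V'$ and $V''$. It is determined by the partial trace of $c$, which involves only the diagonal entries of $c$. These are the same as for $J=1$, because $J_\sigma-1$ lowers $\xi$. So $g=q^{-2h}$, we may take $\iota$ to be the identity, and the invariant is the given datum.

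Finally, an autoequivalence commutes with the action of $P$ on $I$. After a translation it is a rescaling of $\iota$ which preserves $\chi$, that is, a $1$-cocycle on $P$ with values in $(\bC^\times)^I$. Such a cocycle is cohomologous to a character of $P$. A character preserves $J_\sigma$ exactly when it is trivial on all $\alpha-\sigma\alpha$.
\end{proof}

\section{Braided Clifford Algebras}\label{s5}

Fix $\cM=\cM(\Lambda,\psi,\sigma)$. By restriction it is also a module category over $\cC$. Let $\cE_0\subset\cE$ be the categories of $\cC_0$-module and of $\cC$-module endofunctors of $\cM$. Their tensor product is composition, written as juxtaposition, and their unit is $\one$. An object $T$ comes with maps $s:T(X\ot S)\to X\ot T(S)$. The dimension of $T(S_i)$ is independent of $i$, because the matrix of $T$ commutes with the irreducible matrix of $Y_1$. We call it $\dim T$. It is additive and multiplicative.

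With $s=c$, the module $W$ and the components of $B$ are objects of $\cE_0$. Let $L\subset W$ be a subobject. Concretely, $L$ is a family of $P/\Lambda$-graded subspaces $L_i\subset W$ such that
\[(\chi J_\sigma)^{-1}c\,\chi J_\sigma\,(L_{i+\nu}\ot X[\nu])\subset X\ot L_i\qquad\text{for }X=V',V''.\]
Let $B(L)\subset B$ be the subalgebra generated by $L$, and put $\Rel_L=LL\cap\Rel$.

We shall use the following degeneration. Conjugating $J_\sigma$ by $t^{-\xi}\ot t^{-\xi}$ gives module categories $\cM^t$ which depend polynomially on $t\in\bC$. They are equivalent to $\cM$ for $t\neq0$, and $\cM^0$ has $J=1$. The subobjects $L^t=t^{-\xi}L$ have a limit $L^0$ in a product of Grassmannians, and $L^0$ is a subobject of $W$ for $\cM^0$. For $\cM^0$, the flag of \ref{odd}(i) consists of subobjects.

\begin{lem}\label{coideal} Every graded subalgebra $K\subset B$ in $\cE_0$ with $\Delta K\subset BK$ equals $B(K_1)$. For every $L$, the algebra $B(L)$ is quadratic with relations $\Rel_L$, and its Poincar\'e series is $(1+t)^{\dim L}$.
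\end{lem}
\begin{proof}
Let $K\subset K'$ be two such subalgebras, and let $\pi:K'\to Q=K'/K^+K'$ be the projection. Choose a graded section of $\pi$ as a map of plain functors. Multiplication $KQ\to K'$ is onto, by induction on the degree. As $c(K^+B)\subset BK^+$, the map $(1\ot\pi)\Delta$ is left $K$-linear. It sends $kx$, with $x$ in the section, to $k\ot x$ plus terms whose second factor has lower degree. So multiplication is bijective, and the Poincar\'e series of $K'$ is the product of those of $K$ and $Q$.

Take $K'=B$. The series of $K$ divides $(1+t)^{2mn}$, so it is $(1+t)^{\dim K_1}$. This applies to $B(L)$ as well, since $\Delta B(L)\subset B\,B(L)$. In particular $K=B(K_1)$.

Let $\hat B(L)$ be the quadratic algebra with relations $\Rel_L$. It remains to show that $\dim\hat B(L)\leq2^{\dim L}$. First let $J=1$, and choose a subobject $L'\subset L$ with quotient of dimension one. The right module $\hat B(L)/L'\hat B(L)$ is generated in degree zero. Up to degree two it agrees with $B(L)/L'B(L)$, whose series is $1+t$. So its series is $1+t$ too, and $\dim\hat B(L)\leq2\dim\hat B(L')$. Induction gives the bound. In general, the spaces $\Rel_{L^t}$ have constant dimension by the first part. By semicontinuity, the dimension of $\hat B(L)$ in each degree is at most that of $\hat B(L^0)$.
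\end{proof}

\begin{lem}\label{ext} In $\cE_0$ we have $\Hom(L,\one)=\Ext^1(L,\one)=0$.
\end{lem}
\begin{proof}
An extension is given by the off-diagonal part $d$ of $s$. This is determined by its values on $V',V''$ and their duals, subject to linear equations which depend regularly on $t$. The lemma says that the coboundary map, from plain morphisms $L\to\one$ to solutions, is bijective. If this holds at $t=0$, it holds for $t$ near $0$. So we may assume $J=1$. By \ref{odd}(i), we may then replace $L$ by an object of dimension one, of odd weight $\alpha$, on which $s$ is the character $\tau=\kappa\,\Psi(\alpha,\,\cdot\,)$.

If $\alpha\in\Lambda$, then $\tau(\alpha)\in-q^\bZ$, so $\tau(\alpha)\neq1$. Hence this object is never isomorphic to $\one$.

An extension is a family of natural operators $d(i)$ on $\cC_0$, with weights in $\alpha+\Lambda$, such that
\[d(i)(x\ot y)=d(i+\nu')x\ot y+\tau(\nu)\,x\ot d(i)y\]
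for $x,y$ of weights $\nu,\nu'$. We may assume that $d\neq0$ has a single weight $\gamma$, which lies in $\bZ\Pi$. The operator $d$ commutes with the braiding. Apply this to $v_\lambda\ot x$ if $\gamma\neq0$ and $h(\gamma)\geq0$, and to $x\ot w_\lambda$ if $h(\gamma)<0$. For dominant $\lambda\in\Lambda$, hence for all $\lambda\in\Lambda$, we get $\tau(\lambda)=D(\lambda,\gamma)^{-1}$, resp.\ $\tau(\lambda)=D(\gamma,\lambda)$. In both cases $\kappa(\lambda)\Psi(\alpha-\gamma,\lambda)\in q^\bZ$. This fails for the odd weight $\lambda=\alpha-\gamma$.

So $\gamma=0$ and $\alpha\in\Lambda$. Choose a dominant $\lambda\in\Lambda$ with $\tau(\lambda)\neq1$, and write $d(i)v_\lambda=d_iv_\lambda$. Commutation with the braiding on $v_\lambda\ot x$ now gives
\[(1-\tau(\lambda))\,d(i)x=(d_{i+\nu}-\tau(\nu)d_i)\,x\qquad(x\in X[\nu]).\]
Thus $d$ is a coboundary.
\end{proof}

By \ref{odd}(i), the formula
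\begin{equation}\label{tilde}
s(w\ot x)=wx\ot1+w_{-1}x\ot w_0\qquad(x\in X\in\cC)
\end{equation}
makes $\tilde L=\one\oplus L$ an extension of $L$ by $\one$ in $\cE$. Here and below we write morphisms in $\cC_0$ and let them act on $\cM$. When we apply \eqref{tilde} twice to $r\in LL$, the mixed terms factor through $(1+c)r$. So by \ref{odd}(iii), for $r\in\Rel_L$ we have
\begin{equation}\label{rel}
s\bigl((r-\beta_0(r))\ot x\bigr)=r_{-1}x\ot(r_0-\beta_0(r_0))
\end{equation}
in the free algebra on $L$. Let $\beta:\Rel_L\to\one$ be a morphism in $\cE_0$. We define the \emph{Clifford algebra} $\Cl(L,\beta)$ by the generators $L$ and the relations
\[r=\beta_0(r)+\beta(r)\qquad(r\in\Rel_L).\]
By \eqref{rel} and Lemma \ref{coideal}, it is an algebra in $\cE$ of dimension at most $2^{\dim L}$. As an ordinary algebra, it is a quotient of the path algebra with vertices $P/\Lambda$ in which $L_i$ is the space of arrows starting at $i$.

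For $T\in\cE$, let $T_0$ be the largest subobject lying in $\cE_0$.

\begin{thm}\label{cliff} The algebras $T$ in $\cE$ with $T_0=\one$ are exactly the non-zero algebras $\Cl(L,\beta)$. The pair $(L,\beta)$ is determined by $T$.
\end{thm}
\begin{proof}
Complete $U$ and $U_0$ to the algebras of natural operators on $\cC$ and $\cC_0$. As $U$ is free of finite rank over $U_0$, statement \ref{odd}(ii) remains true. By naturality, $s$ is given by a map $\delta:T\to U\ot T$. It makes $T$ a comodule algebra for the coproduct twisted by $\chi J_\sigma$. This twist lies in $U_0\ot U_0$, so it preserves the filtration.

Put $T_k=\delta^{-1}(U_k\ot T)$; for $k=0$ this is the subobject defined above. These form an algebra filtration, and $\delta T_k\subset\sum_jU_j\ot T_{k-j}$ by coassociativity, cf.\ \cite[\S4]{mom}. Hence $\gr T$ is a graded comodule algebra over the twisted $B\#U_0$, that is, a graded $B$-comodule algebra in $\cE_0$. The components $\gr_kT\to B_kT_0$ of the coaction form a homomorphism of comodule algebras. They are injective by the definition of $T_k$.

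Let $T_0=\one$. By Lemma \ref{coideal}, $\gr T=B(L)$ for a unique $L\subset W$. The extensions $T_1$ and $\tilde L$ induce the same map $L\to W$. So their Baer difference lies in $\cE_0$. By Lemma \ref{ext}, there is a unique isomorphism of extensions $\tilde L\cong T_1$. Thus $T$ is generated by $L$.

The product in $T$ of $r\in\Rel_L$ lies in $T_1$. Write it as $\beta_0(r)+\beta(r)+\zeta(r)$, with $\beta(r)\in\one$ and $\zeta(r)\in L$. By \eqref{rel}, $\beta+\zeta$ is a morphism to $T$ from the object $\Rel_L$ of $\cE_0$. Its image therefore lies in $T_0$. So $\zeta=0$, and $\beta$ is a morphism in $\cE_0$. The resulting surjection $\Cl(L,\beta)\to T$ is bijective, because $\dim T=2^{\dim L}$. This construction of $(L,\beta)$ involves no choices.

Conversely, let $T=\Cl(L,\beta)\neq0$, and filter it by word length. The part of length zero is $\one$, as $\one$ is simple. By Lemma \ref{coideal} there is a surjection $B(L)\to\gr T$. Its composite with the map $\gr T\to B$ given by the coaction is the inclusion. So the word filtration coincides with $(T_k)$. In particular $T_0=\one$, and the construction above returns $(L,\beta)$.
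\end{proof}

\section{Hecke Symmetries of Type $(m|n)$}\label{s6}

A quintuple $(\Lambda,\psi,\sigma;L,\beta)$ consists of a Belavin--Drinfeld datum, a subobject $L\subset W$ and a morphism $\beta:\Rel_L\to\one$ in $\cE_0$. Two quintuples are \emph{equivalent} if they have the same datum and their pairs $(L,\beta)$ differ by a translation of $P/\Lambda$ and a character of $P$ trivial on all $\alpha-\sigma\alpha$.

A quintuple is \emph{non-degenerate} if $\Cl(L,\beta)$, as an ordinary algebra, is a full matrix algebra. Let then $\Sigma$ be its simple module. For $X\in\cC$, formula \eqref{tilde} makes $X\ot\Sigma$ a module again. So
\[F(X)=\Hom_{\Cl(L,\beta)}(\Sigma,X\ot\Sigma)\]
is a fiber functor with $\dim F(X)=\dim X$. The operator $(\chi J_\sigma)^{-1}\check R\,\chi J_\sigma$ on $V\ot V$ induces a Hecke symmetry on $F(V)\ot F(V)$.

\begin{thm}\label{main} Let $q$ be not a root of unity. This construction is a bijection from the equivalence classes of non-degenerate quintuples $(\Lambda,\psi,\sigma;L,\beta)$ to the conjugacy classes of Hecke symmetries with Poincar\'e series $(1+t)^n(1-t)^{-m}$.
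\end{thm}
\begin{proof}
By \ref{hai}, we have to classify up to equivalence the module categories $\cN_F$ with $\dim F(V)=m+n$.

By Theorems \ref{ss} and \ref{bd}, $\cM_F\cong\cM(\Lambda,\psi,\sigma)$ for a unique datum. Let $\jmath:\cM_F\to\cA_F$ be the inclusion, and let $\omega'$ be right adjoint to $\omega\jmath$. The functor $\omega'$ is exact and faithful. So $\cN_F$ is, as a module category over $\cC$, the category of modules over the algebra $T=\omega'\omega\jmath$ in $\cE$. For $Z\in\cE_0$, adjunction and \eqref{univ} give
\begin{equation}\label{full}
\Hom_\cE(Z,T)=\Hom(\omega\jmath Z,\omega\jmath)=\Hom(\jmath Z,\jmath).
\end{equation}
Since $\jmath$ is fully faithful, this is $\Hom_{\cE_0}(Z,\one)$. So $T_0=\one$, and $T=\Cl(L,\beta)$ by Theorem \ref{cliff}. The quintuple is non-degenerate, because $\cN_F$ is the category of vector spaces. Only the identification of $\cM_F$ with $\cM(\Lambda,\psi,\sigma)$ was chosen. By Theorem \ref{bd}, the class of the quintuple thus depends only on $F$. Equivalent quintuples clearly give isomorphic fiber functors.

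Conversely, let $F$ come from a non-degenerate quintuple, with category $\cM$ and algebra $T=\Cl(L,\beta)$. We must show that the procedure above returns this quintuple. By \eqref{univ}, the free module functor $\cM\to\cN_F$ has the form $\omega\jmath$ for a $\cC_0$-module functor $\jmath:\cM\to\cA_F$. Let $\jmath'$ be right adjoint to $\jmath$. Equation \eqref{full} holds again, and $T_0=\one$. So $\Hom(Z,\jmath'\jmath)=\Hom(Z,\one)$ for all $Z\in\cE_0$. Hence $\jmath'\jmath=\one$, and $\jmath$ is fully faithful.

Let $S\in\cM$ be simple. Choose a simple subobject $S'$ and a simple quotient $S''$ of $\jmath S$. By Theorem \ref{ss}, $S'$ is a summand of some $Y\ot S''$. We obtain a non-zero morphism $\jmath(Y\ot S)\to S'\subset\jmath S$. It comes from a non-zero morphism $Y\ot S\to S$, which is split surjective. So $\jmath S=S'$. Since $\cM_F$ is indecomposable, $\jmath$ is an equivalence onto $\cM_F$, as required.
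\end{proof}

The dimension vector of $\Sigma$ is an eigenvector of $Y_1$, so it is constant, say $d$. Comparing dimensions we get
\begin{equation}\label{index}
d^2\,[P:\Lambda]=2^{\dim L}.
\end{equation}
In particular, only finitely many lattices $\Lambda$ occur. For $n=0$ we have $W=0$, so $\Lambda=P$, and we obtain the following.

\begin{cor} The Hecke symmetries of type $(m|0)$ are, up to conjugation and without repetition, the operators $J_\sigma^{-1}\flip D\Theta J_\sigma$ on $\bC^m\ot\bC^m$ attached to the Belavin--Drinfeld data with $\Lambda=P$.
\end{cor}

\begin{cor} If $R$ is of type $(m|n)$, then $\mathsf S_R$ and $\wedge_R$ are left and right Noetherian.
\end{cor}
\begin{proof}
We have $\mathsf S_R=F(\mathsf S)$, where $\mathsf S=\mathsf S_{\check R}$. Let $\mathsf S'$ be $\mathsf S$ with its product twisted by $\chi J_\sigma$. A left ideal $\mathfrak a\subset\mathsf S_R$ gives a submodule $\mathfrak a\ot\Sigma$ of $F(\mathsf S)\ot\Sigma\cong\mathsf S'\ot\Sigma$, a free $\mathsf S'$-module of finite rank. Filter $\mathsf S'$ by $\xi$ plus a large multiple of the degree. The associated graded algebra is $\mathsf S$ twisted by $\chi$, which is a quotient of a skew polynomial ring. So $\mathsf S'$, and hence $\mathsf S_R$, is left Noetherian. For right ideals, conjugate $R$ by the flip. The proof for $\wedge_R$ is the same.
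\end{proof}

We close with the case $m=n=1$ of \cite{hai99}, to show how the data are used. Here $\Pi$ is empty, and $W_\pm$ are lines of weights $\pm\alpha$, where $\alpha=\epsilon_1-\epsilon_2$. They have the same character $\kappa$, with $\kappa(\alpha)=-1$ and $\kappa^2$ of infinite order. Thus $W_+W_-$ is never isomorphic to $\one$. The isomorphisms $W_+W_+\cong\one$, $W_-W_-\cong\one$ and $W_+\cong W_-$ all require $2\alpha\in\Lambda$. They hold when $\psi(2\alpha,\,\cdot\,)$ equals $\kappa^{-2}$, $\kappa^2$ and $1$ respectively, so they exclude one another. The quiver of a non-degenerate quintuple is connected, so $\alpha$ generates $P/\Lambda$. With \eqref{index} this leaves three cases.
\begin{enumerate}
\item $L=0$. Then $\Lambda=P$ and $\psi$ is arbitrary.
\item $\dim L=1$. Then $\Lambda$ is one of the two sublattices of index $2$ which do not contain $\alpha$. Either $L=W_\pm$ and $\beta\neq0$, or $L$ is the graph of an isomorphism $W_+\cong W_-$ and $\beta=0$. Each choice determines $\psi$, and a character of $P$ normalizes the remaining scalar. This gives six classes.
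\item $L=W$. For index $4$ we would have $\beta=0$, and the algebra would not be simple. So $\Lambda=P$. Either $\beta=0$ and $\psi$ is arbitrary, or $\beta\neq0$ on one of $W_\pm W_\pm$, with two values of $\psi$ for each sign.
\end{enumerate}
Thus for a fixed $q$, the Hecke symmetries of birank $(1,1)$ form two one-parameter families, which are Manin's, and ten further conjugacy classes.

\end{document}
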